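\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}_F}
\newcommand{\ve}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{Branching random walks in random environment and super-Brownian motion in the critical two-dimensional stochastic heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study critical branching random walks on $\Z^d$, $d=1,2$, whose offspring laws are i.i.d.\ in time and space. For $d=1$, Nakashima proved convergence to super-Brownian motion in a white noise environment under fourth moment bounds. We show that, once the variances converge, two Lindeberg conditions are necessary and sufficient for this convergence. For $d=2$ we prove convergence, with $N\log N$ particles and $2+\ve$ moments, when the variance of the environment lies in the critical window of the directed polymer. The limit is a new continuous measure valued Markov process, and its Laplace functional is an explicit expression in the critical stochastic heat flow. Below the window the limit is deterministic, and above it the limit is zero. In the plane, Lindeberg conditions are not sufficient.
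\end{abstract}

\noindent{\bf Key words:} Superprocesses in random environment, Branching random walks, Critical stochastic heat flow, Duality, Lindeberg condition

\bigskip
We write $\cM(\R^d)$ for the finite measures with the weak topology, $\nu(\phi)=\int\phi\,d\nu$, and $C_c^+$ for the nonnegative continuous functions with compact support. For functions on $\Z^d$, $\|\cdot\|_1$, $\|\cdot\|_2$ and $\langle\cdot,\cdot\rangle$ refer to counting measure.

\section{Introduction}

Super-Brownian motion is the diffusive limit of critical branching random walks; see \cite{Per}. Mytnik \cite{Myt} let all particles branch in a common random environment, white in time and continuous in space, and constructed the corresponding superprocess. In the model of Birkner, Geiger and Kersting \cite{BGK}, the environment is independent in space as well. Nakashima \cite{Nak} found its scaling limit in one dimension. Suppose that the mean offspring number has variance $\beta^2N^{-1/2}$, that the offspring variance tends to $\gamma$, and that certain fourth moments are bounded. Then the limit has a density, which solves the martingale problem for
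\begin{equation}\label{spde}
\partial_tu=\tfrac12\Delta u+\sqrt{\gamma u+2\beta^2u^2}\,\dot W ,
\end{equation}
where $\dot W$ is time-space white noise. The preprint of \cite{Nak} states uniqueness for rapidly decreasing initial densities, and the journal version characterizes the limit as the unique solution of the martingale problem. Uniqueness comes from an exponential duality with
\begin{equation}\label{dual}
\partial_tv=\tfrac12\Delta v-\tfrac\gamma2v^2+\sqrt2\beta\,v\dot W .
\end{equation}

Later work has treated static environments in $d=1,2$ \cite{PR}, the long time behaviour in spatially coloured environments \cite{CRZ,HXX}, and bounded density dependent branching rates in $d=1$ \cite{LXY}. For the model of \cite{BGK} we know of no weakening of the hypotheses of \cite{Nak}, and of no scaling limit in $d=2$. There both (\ref{spde}) and (\ref{dual}) are ill posed. Even the linear equation, $\gamma=0$, acquired a nontrivial solution only with the critical stochastic heat flow of Caravenna, Sun and Zygouras \cite{CSZ3}; see also \cite{Tsa}, and \cite{DHP} for universality among linear systems. That flow is measure valued, so the term $v^2$ in (\ref{dual}) has no direct meaning.

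In this paper we find the exact condition for convergence in $d=1$, and we construct the limit in $d=2$. The starting point is that the drift in (\ref{dual}) is a constant multiple of the squared noise coefficient. Hence (\ref{dual}) arises from the linear equation by a change of measure whose density involves only the total mass and its quadratic variation. This density is bounded, and it still makes sense for $d=2$. Such changes of measure go back to Dawson \cite{Daw}, and duality with error terms is taken from \cite[Section 4.4]{EK} and \cite{Myt2}. The martingale structure of the critical flow is studied in \cite{Nak2}; we derive the part that we need.

\section{Branching random walks in random environment}

Let $d\in\{1,2\}$. For each $N$, let $\{q_{n,x}:n\ge0,\ x\in\Z^d\}$ be i.i.d.\ random probability distributions on $\{0,1,2,\dots\}$. The particles evolve as follows.
\begin{enumerate}[i)]
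\item The initial configuration $B_0$ is finite, deterministic, and carried by one of the two parity classes of $\Z^d$.
\item Given the environment, particles act independently. A particle at $x$ at time $n$ jumps to a uniformly chosen neighbour. There it is replaced by $k$ children with probability $q_{n,x}(k)$, independently of the jump.
\end{enumerate}
Let $B_n(x)$ be the number of particles at $x$ at time $n$. The law $\Pb$ includes the environment. Let $V$ have conditional law $q=q_{0,0}$, and put
\[
m=\E[V\mid q],\qquad \xi=m-1,\qquad \sigma_N^2=\E[\xi^2],\qquad \gamma_N=\E[V(V-1)].
\]
The versions of $m,\xi$ at $(n,x)$ are $m_{n,x},\xi_{n,x}$. Let $P$ be the transition operator of simple random walk, $p_j$ the kernel of $P^j$, $u_j=\|p_j\|_2^2$ and $R_n=\sum_{j=1}^nu_j$. Let $g_t$ be the centred Gaussian density with covariance $(t/d)\,\mathrm{Id}$. With $\ell_N=1$ for $d=1$ and $\ell_N=\log N$ for $d=2$, we set
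\[
K_N=N\ell_N,\qquad X^{(N)}_t=\frac1{K_N}\sum_xB_{\lfloor Nt\rfloor}(x)\,\delta_{x/\sqrt N}.
\]

\noindent{\bf Assumption A.} $\E V=1$, $\gamma_N\to\gamma\in(0,\infty)$, $X_0^{(N)}\to\mu$ in $\cM(\R^d)$, and
\[
\sqrt N\sigma_N^2\to\beta^2\in(0,\infty)\quad(d=1),\qquad
\vartheta_N:=(\sigma_N^2R_N-1)\log N\to\vartheta\in\R\quad(d=2).
\]
For $d=1$ we consider the Lindeberg conditions
\begin{equation}\tag{L}
\E[V^2;V>\ve N]\to0,\qquad \sqrt N\,\E[m^2;m>\ve\sqrt N]\to0\qquad\text{for all }\ve>0.
\end{equation}
For $d=2$ we consider a moment condition and an energy condition:
\begin{gather}
\sup_N\E[V^{r_0}]<\infty\quad\text{for some }r_0>2,\tag{M}\\
\lim_{\ve\downarrow0}\limsup_{N\to\infty}I(\ve,B_0)=0,\qquad
I(\ve,B):=\frac{N^{d/2-1}}{K_N^2}\sum_{0\le j\le\ve N}\|P^jB\|_2^2.\tag{E}
\end{gather}
Condition (E) is automatic for $d=1$. For $d=2$ it holds if $\max B_0=O(\log N)$. By the Gaussian upper bound on $p_j$, it also holds if $\iint\log^+(1/|x-y|)\mu(dx)\mu(dy)<\infty$ and $B_0(x)$ is the integer part of $K_N\mu(C_x)$, where the $C_x$ are the cells of the rescaled even lattice.

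\medskip
\noindent{\bf Example.} Fix an integer $k_0>\gamma+1$, and let
\[
q^*(0)=\frac{\gamma_N}{k_0},\qquad q^*(1)=1-\frac{\gamma_N}{k_0-1},\qquad q^*(k_0)=\frac{\gamma_N}{k_0(k_0-1)}.
\]
For large $N$ put $q=q^*\pm\sigma_N(\delta_1-\delta_0)$ with a fair sign. This \emph{reference environment} has the prescribed $\sigma_N$ and $\gamma_N$, and $V$ is bounded. It satisfies (L), (M) and, for $d=1$, the assumptions of \cite{Nak}.

\medskip
To describe the limit, fix $\phi\in C_c^+$ and define a measure valued process $\cZ=\cZ^\phi$. For $d=1$, its density solves (\ref{dual}) with $\gamma=0$ and initial value $\phi$. For $d=2$, we set $\cZ_s(dy)=2\int\phi(x)\mathscr Z^\vartheta_{0,s}(dx,dy)$, where $\mathscr Z^\vartheta$ is the critical stochastic heat flow as normalized in \cite{CSZ3}. In both cases $\E[\cZ_s(dy)]=(g_s*\phi)(y)dy$. By Lemma \ref{poly} below, $M_s=\cZ_s(1)$ is a continuous martingale, and
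\[
Y_t(\nu)=\lim_{\ve\downarrow0}\cZ_{t-\ve}(g_\ve*\nu)
\]
exists in probability for $t>0$ and $\nu\in\cM(\R^d)$. Let $\kappa=\gamma/(4\beta^2)$ for $d=1$ and $\kappa=\gamma/(4\pi)$ for $d=2$. Define
\begin{equation}\label{laplace}
\cE_t=\exp\Big(-\kappa(M_t-M_0)-\frac{\kappa^2}2\langle M\rangle_t\Big),\qquad
L_t(\nu,\phi)=\E\big[\cE_t\,e^{-Y_t(\nu)}\big].
\end{equation}

\begin{thm}\label{main}
Suppose Assumption A.
\begin{enumerate}[(i)]
\item Assume {\rm(L)} if $d=1$, and {\rm(M)} and {\rm(E)} if $d=2$. Then $X^{(N)}$ converges in law in $D([0,\infty),\cM(\R^d))$ to a continuous Markov process $X$. Its law is determined by $X_0=\mu$ and
\[
\E\big[e^{-X_{s+t}(\phi)}\,\big|\,X_{s'},\ s'\le s\big]=L_t(X_s,\phi),\qquad s\ge0,\ t>0,\ \phi\in C_c^+ .
\]
For $d=1$, $X$ is the solution of (\ref{spde}) constructed in \cite{Nak}.
\item If $d=1$, $\mu\ne0$ and $X^{(N)}$ converges in law to this process $X$, then {\rm(L)} holds.
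\end{enumerate}
\end{thm}

The second theorem shows what happens in the plane when the hypotheses fail.

\begin{thm}\label{sharp}
Let $d=2$ and $t>0$. Suppose {\rm(E)} and Assumption A, except for the convergence of $\vartheta_N$.
\begin{enumerate}[(i)]
\item If $\vartheta_N\to-\infty$, then $X_t^{(N)}\to(g_t*\mu)(x)dx$ in probability.
\item If $\vartheta_N\to+\infty$ and {\rm(M)} holds, then $X^{(N)}_t\to0$ in probability.
\item For all $\gamma>0$ and $\vartheta\in\R$ there are environments satisfying Assumption A, with $V\le N^{3/4}+O(1)$, for which $X_t^{(N)}\to(g_t*\mu)(x)dx$ in probability.
\end{enumerate}
\end{thm}

\noindent{\bf Remark.} The bound $\sup_N\E V^4<\infty$, which is one of the assumptions of \cite{Nak}, already implies (L).

\medskip
\noindent{\bf Remark.} Let $\mu=f\,dx$ with $f\in C_c^+$, so that $Y_t(\mu)=\cZ_t(f)$. Replace $\phi$ by $a\phi$ in (\ref{laplace}) and expand to second order as $a\downarrow0$. Since $\E\langle M\rangle_t=\mathrm{Var}\,M_t$, we obtain
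\[
\mathrm{Var}\,X_t(\phi)=\mathrm{Var}\,\cZ_t(f)+2\kappa\,\mathrm{Cov}(\cZ_t(f),M_t).
\]
For nonzero $f,\phi$ both terms are positive, because the covariance kernel of the flow is positive \cite{CSZ3}. The first is quadratic in $f$ and the second is linear. Thus the planar limit is random, and it is neither super-Brownian motion nor the stochastic heat flow.

\medskip
\noindent{\bf Remark.} Some condition like (E) is needed for $d=2$. If all particles start at the origin in the reference environment, the conditional mean of $X_t^{(N)}(1)$ given the environment is a multiple of the point-to-plane partition function. This tends to $0$ in probability \cite{CSZ2}. We do not claim that (M) and (E) are necessary, and we do not treat $d\ge3$.

\section{Proof of Theorem \ref{main}}

The proof has four steps:
\begin{enumerate}[i)]
\item Tightness.
\item Approximate duality with a directed polymer.
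\item Identification and uniqueness of the limit.
\item Necessity of (L).
\end{enumerate}
Four estimates are postponed to Section \ref{facts}. We usually omit the index $N$, take $N$ large, and fix a time horizon $T$. Constants may depend on $T$ and $\phi$, but not on $N$. Put $\rho=KN^{-d/2}$. We have $u_j\le C(j+1)^{-d/2}$, and $u_j=1/(\pi j)+O(j^{-2})$ if $d=2$. Hence
\[
1+R_{\lfloor TN\rfloor}\le C\rho,\qquad \sigma^2\rho\to\beta^2\quad(d=1),\qquad\sigma^2\rho\to\pi\quad(d=2).
\]

We first define the polymer. Let $\eta_{k,x}$ be i.i.d., uniform on $\{-\sigma,\sigma\}$ and independent of $B$. Let $w_0=K^{-1}\phi(\cdot/\sqrt N)$ on one parity class and $w_0=0$ on the other, and set
\[
z_k=Pw_k,\qquad w_{k+1}(x)=(1+\eta_{k,x})z_k(x),\qquad Z_k=2\rho Kz_k,\qquad
\cZ^{(N)}_s=\frac1K\sum_xZ_{\lfloor Ns\rfloor}(x)\delta_{x/\sqrt N}.
\]
We use the following result, which is in \cite{AKQ,CSZ1} for $d=1$. For $d=2$ it is \cite[Theorem 1.1]{CSZ3}, applied to $\pm1$ disorder at the inverse temperature $\beta_N$ given by $\tanh\beta_N=\sigma_N$.

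\begin{thm}\label{cited}
If $\sigma_N$ is as in Assumption A, the finite dimensional distributions of $\cZ^{(N)}$ converge to those of $\cZ^\phi$, for the vague topology.
\end{thm}

The sources round time and space slightly differently. This has no effect, because one time step changes $\cZ^{(N)}$ by a factor $1+O(\sigma)$ and a displacement $N^{-1/2}$, and because the mean total mass is controlled by $\|w_0\|_1$.

Let $A$ denote either $B$ (with $\iota=1$) or $Z$ (with $\iota=0$), and let $(\cF_k)$ be the filtration of the steps before time $k$. For bounded $f$,
\begin{equation}\label{dec}
\langle A_{k+1},f\rangle-\langle A_k,Pf\rangle=\sum_y\Delta_{k,y}(f).
\end{equation}
For $Z$, $\Delta_{k,y}(f)=\eta_{k,y}Z_k(y)Pf(y)$. For $B$,
\[
\Delta_{k,y}(f)=\xi_{k,y}B_k(y)Pf(y)+\sum_i\big(V_if(y+e_i)-m_{k,y}Pf(y)\big),
\]
where $i$ runs over the particles at $y$, with jumps $e_i$ and offspring numbers $V_i$. Given $\cF_k$, the $\Delta_{k,y}(f)$ are independent in $y$ and centred, and
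\begin{equation}\label{var}
\E[\Delta_{k,y}(f)^2|\cF_k]=\sigma^2A_k(y)^2Pf(y)^2+\iota A_k(y)\big[(1+\gamma_N)P(f^2)(y)-(1+\sigma^2)Pf(y)^2\big].
\end{equation}
Define $U_0=1$, $U_n=\sigma^2\sum_{j=1}^nu_jU_{n-j}$ and $\Lambda_n=U_0+\dots+U_n$.

\begin{lem}\label{second}
Under Assumption A, the following hold for $n\le TN$.
\begin{enumerate}[(a)]
\item $\Lambda_n\le C\ell$. If $d=2$, then $\lim_{\delta\downarrow0}\limsup_N\Lambda_{\lfloor\delta N\rfloor}/\ell=0$.
\item For deterministic $A_0$, with $C$ independent of $A_0$,
\[
\frac1{K^2}\sum_{k<n}\E\big[\sigma^2\|A_k\|_2^2+\|A_k\|_1\big]\le C\frac{\Lambda_n}\ell\Big(I\big(\tfrac nN,A_0\big)+\frac nN\frac{\|A_0\|_1}K\Big).
\]
\item $\E\|Z_n\|_2^2\le C\ell\rho K$. If $\sup_x\E A_0(x)^2=O(\rho^2)$, then $\sup_x\E A_n(x)^2\le C\ell\rho^2$.
\item Let $A_0$ be deterministic, satisfy {\rm(E)}, and have $\|A_0\|_1=O(K)$. Then $\E\|A_n\|_1^2\le CK^2$, and $\lim_{\ve\downarrow0}\limsup_N\E I(\ve,A_{\lfloor Nt\rfloor})=0$ for every $t\ge0$. If $d=2$, then also $\E I(1,A_\tau)\le C$ for all stopping times $\tau\le TN$.
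\end{enumerate}
\end{lem}

Note that $Z_0$ satisfies (E), since $\|P^jZ_0\|_2^2\le C\rho K$.

\subsection{Tightness}

\begin{lem}\label{tight}
Under Assumption A and {\rm(E)}, the processes $X^{(N)}$ and $\cZ^{(N)}$ are tight in $D([0,\infty),\cM(\R^d))$. The limit points of $\cZ^{(N)}$ are continuous. So are those of $X^{(N)}$ in the reference environment.
\end{lem}

\begin{proof}
Let $X^A$ be the rescaled process of $A$. For $f\in C_b^2$ put $f_N=f(\cdot/\sqrt N)$, so that $|Pf_N-f_N|\le C/N$. By (\ref{dec}), $X^A(f)$ is a martingale plus a drift, and the steps of the drift are at most $CX^A(1)/N$. The mass $X^A(1)$ is a martingale bounded in $L^2$.

Let $\tau\le TN$ be a stopping time and $n\le\delta N$. By (\ref{var}) and Lemma \ref{second}(b), the increment of the martingale part over $[\tau,\tau+n]$ has second moment at most
\[
C\,\frac{\Lambda_{\lfloor\delta N\rfloor}}\ell\,\big(\E I(\delta,A_\tau)+\delta\big).
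\]
This vanishes as $N\to\infty$ and then $\delta\to0$. For $d=2$ use Lemma \ref{second}(a) and (d). For $d=1$ use
\begin{equation}\label{Ione}
I(\delta,A)\le C(\sqrt\delta+N^{-1/2})(\|A\|_1/K)^2 .
\end{equation}
Thus $X^A(f)$ is tight by Aldous' criterion \cite{Ald}.

Take $0\le\chi_R\le1$ with $\chi_R=0$ on $\{|x|\le R\}$, $\chi_R=1$ on $\{|x|\ge2R\}$, and second derivatives $O(R^{-2})$. Then $X^A_t(\chi_R)+CR^{-2}\int_0^{\lfloor Nt\rfloor/N}X^A_s(1)ds$ is a nonnegative submartingale. Therefore
\[
\Pb\Big(\sup_{t\le T}X_t^A(\chi_R)>\ve\Big)\le\ve^{-1}\big(X_0^A(\chi_R)+CR^{-2}\big).
\]
With Doob's inequality for the mass this gives compact containment, and Jakubowski's criterion \cite{Jak} gives tightness.

The jumps of $\cZ^{(N)}(f)$ are at most $C(\sigma+1/N)\cZ^{(N)}(1)$. In the reference environment, the $k$-th jump of $X^{(N)}(f)$ has in addition $K^{-1}$ times a sum of $\|B_k\|_1$ bounded, conditionally independent, centred terms. This part has fourth moment $O(K^{-2})$, and $NK^{-2}\to0$. So in both cases the largest jump tends to $0$ in probability.
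\end{proof}

Put $M^{(N)}=\cZ^{(N)}(1)$, and introduce
\[
c=\frac{\gamma_N-\sigma^2}{2\sigma^2},\qquad \kappa_N=\frac c{2\rho},\qquad \tau=\min\{k:\ c\|w_k\|_1>\sigma^{-1/2}\}.
\]
Then $\kappa_N\to\kappa$, $c\|w_k\|_1=\kappa_NM^{(N)}_{k/N}$, and $c^2\sigma^2\sum_{k<n}\|z_k\|_2^2=\kappa_N^2\langle M^{(N)}\rangle_{n/N}$. By Doob's inequality, $\Pb(\tau\le TN)\le C\sigma^{1/2}\to0$.

\begin{lem}\label{poly}
$\cZ$ has a continuous version, $M$ is a square integrable martingale, and $(\cZ^{(N)},\langle M^{(N)}\rangle)$ converges in law to $(\cZ,\langle M\rangle)$. For $\nu\in\cM(\R^d)$, the process $\cZ_s(g_{t-s}*\nu)$, $0\le s<t$, is a nonnegative martingale. In particular $Y_t(\nu)$ exists.
\end{lem}

\begin{proof}
Theorem \ref{cited} and Lemma \ref{tight} give convergence in $D$ to a continuous limit. Since $M^{(N)}$ is bounded in $L^2$, the identity $\E[Z_{k+j}|\cF_k]=P^jZ_k$ passes to the limit and gives both martingale properties. Local martingales that converge in law, and whose largest jumps are bounded in $L^1$, converge jointly with their square brackets \cite[VI.6.26 and VI.6.30]{JS}. Thus $[M^{(N)}]$ converges to $\langle M\rangle$, jointly with $\cZ^{(N)}$. Up to $\tau$, the jumps of $M^{(N)}$ are at most $C\sigma^{1/2}$. Hence the martingale $[M^{(N)}]-\langle M^{(N)}\rangle$, stopped at $\tau$, has second moment $O(\sigma)$.
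\end{proof}

\subsection{Approximate duality with a directed polymer}

Fix $r\in(2,2.05)$, with $r<r_0$ if $d=2$. Put $m_2=\E[V^2|q]$ and
\[
\omega_N=\E|\xi|^r+\rho^{1-r}\E V^r+\rho^{-r/2}\E m_2^{r/2}.
\]

\noindent{\bf Assumption B.} $\omega_N=o(N^{(r-3)/2})$ if $d=1$, and $\omega_N=o(1)$ if $d=2$.

\begin{lem}\label{trunc}
To prove convergence of the finite dimensional distributions in Theorem \ref{main}(i), we may suppose Assumption B.
\end{lem}

\begin{proof}
For $d=2$, (M) bounds $\E V^r$, $\E m_2^{r/2}$ and $\E|\xi|^{r_0}$. Since $\E\xi^2\to0$, interpolation gives $\E|\xi|^r\to0$.

For $d=1$, choose $\ve_N\to0$ so slowly that $\ve_N\sqrt N\to\infty$ and both quantities in (L), at $\ve=\ve_N$, are at most $\ve_N^2$. Let $V'=V\one\{V\le\ve_NN,\ m\le\ve_N\sqrt N\}$ and $m'=\E[V'|q]$. Then $a:=1-\E V'\le2\ve_N/N$, and
\begin{align*}
\E[V^2-V'^2]&\le\E[V^2;V>\ve_NN]+\ve_NN\,\E[m;m>\ve_N\sqrt N]\le2\ve_N^2,\\
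\E[(m-m')^2]&\le\E[m^2;m>\ve_N\sqrt N]+\ve_N\sqrt N\,\E[V;V>\ve_NN]\le2\ve_N^2/\sqrt N .
\end{align*}
Let $V''$ be $V'$ plus an independent Bernoulli$(a)$ variable. Its environment satisfies Assumption A with the same $\beta,\gamma$. It also satisfies Assumption B, because $V''\le2\ve_NN$, $m''\le2\ve_N\sqrt N$ and $m_2''\le4\ve_N^2N^{3/2}$ give $\omega_N\le C\ve_N^{r-2}N^{(r-3)/2}$. Couple the three systems so that $B'\le B$ and $B'\le B''$. Then $\E\|B_n-B_n''\|_1\le2na\|B_0\|_1=o(N)$.
\end{proof}

The next lemma compares, at one site, a step of $B$ with a tilted step of the polymer.

\begin{lem}\label{step}
Let $w\ge0$ be bounded, $x\in\Z^d$, $z=Pw(x)$, and let $b\ge0$ be an integer. Let $e$ be an independent uniform unit vector of $\Z^d$, let $\eta=\eta_{0,0}$, and put
\[
\alpha=\E\Big[\E\big[e^{-Vw(x+e)}\,\big|\,q\big]^b\Big],\qquad \tilde\alpha=\E\big[(1-c\eta z)e^{-b(1+\eta)z}\big].
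\]
Then
\[
|\alpha-\tilde\alpha|\le Cb\big(P(w^2)(x)-z^2\big)+C\omega_N(b^r+\rho^{r-1}b)P(w^r)(x).
\]
\end{lem}

We call $B_0$ \emph{regular} if the $B_0(x)$ are independent Poisson variables whose means $\lambda(x)$ are finitely supported in one parity class, with $\max\lambda=O(\rho)$ and $\|\lambda\|_1=O(K)$. Let $G^A_n=\{\max_{k\le n}\|A_k\|_1\le\Theta_AK\}$. For $d=1$ take $\Theta_A=\infty$ and $H_A=1$. For $d=2$ take
\[
\Theta_B=N^{3/5},\qquad\Theta_Z=N^{1/10},\qquad H_A=\ell\,(N^{1/10}\Theta_A)^{r-2}.
\]

\begin{lem}\label{rth}
Under Assumptions A and B, for regular $B_0$ and $n\le TN$,
\[
\sup_x\E[B_n(x)^r;G_n^B]\le CH_B\rho^r,\qquad \sum_x\E[Z_n(x)^r;G_n^Z]\le CH_Z\rho^{r-1}K .
\]
\end{lem}

From now on $w_0$ lives on the parity class of $B_n$, so that $\langle B_n,w_0\rangle=X^{(N)}_{n/N}(\phi)$. Let $\cE^{(N)}$ be defined as in (\ref{laplace}) from $\kappa_N$ and $M^{(N)}$.

\begin{prop}\label{duality}
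Under Assumptions A and B, for regular $B_0$ and $n\le TN$,
\[
\E\big[e^{-\langle B_n,w_0\rangle}\big]-\E\big[\cE^{(N)}_{n/N}\,e^{-\langle\lambda,w_n\rangle}\big]\to0 .
\]
\end{prop}

\begin{proof}
Put $D_k=\prod_{i<k\wedge\tau}\prod_x(1-c\eta_{i,x}z_i(x))$. For $i<\tau$ we have $|c\eta_{i,x}z_i(x)|\le\sigma^{1/2}$, so $D_k>0$. Since $\sum_x\eta_{i,x}z_i(x)=\|w_{i+1}\|_1-\|w_i\|_1$, the inequality $1-s\le e^{-s}$ gives
\[
D_k\le e^{c\|w_0\|_1}\le C .
\]
We interpolate by
\[
\Xi_k=\E\big[D_k\one_{\{k\le\tau\}}e^{-\langle B_{n-k},w_k\rangle}\big],\qquad0\le k\le n.
\]
Condition on $B_{n-k-1}$ and on the polymer up to time $k$. Let $\alpha_x,\tilde\alpha_x$ be as in Lemma \ref{step}, with $w=w_k$ and $b=B_{n-k-1}(x)$. On $\{k<\tau\}$ both lie in $[0,1]$. On this event the conditional expectations in $\Xi_k$ and $\Xi_{k+1}$ are $D_k\prod_x\alpha_x$ and $D_k\prod_x\tilde\alpha_x$. Hence
\[
|\Xi_k-\Xi_{k+1}|\le C\Pb(\tau=k)+C\E\Big[\min\Big\{1,\sum_x|\alpha_x-\tilde\alpha_x|\Big\};k<\tau\Big].
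\]
We bound the minimum by $1$ off $G_n^B$. On $G_n^B$ we use Lemmas \ref{step} and \ref{rth}, the independence of $B$ and $w$, and $\E B_j(x)\le C\rho$. This gives
\begin{align}\label{errors}
C^{-1}|\Xi_0-\Xi_n|\le{}&\Pb(\tau\le n)+n\Pb\big((G_n^B)^c\big)+\rho\sum_{k<n}\E\big[\|w_k\|_2^2-\|z_k\|_2^2\big]\notag\\
&+\omega_NH_B\rho^r\sum_{k<n}\E\Big[\sum_xw_k(x)^r;k<\tau\Big].
\end{align}

The first term tends to $0$. The second is zero for $d=1$. For $d=2$ we have $\E\|B_0\|_2^2\le C\rho K$, hence $\E I(T,B_0)\le C$. Then (\ref{var}) and Lemma \ref{second}(b) give $\E\|B_n\|_1^2\le CK^2$, and by Doob's inequality the second term is $O(N\cdot N^{-6/5})$.

For the third term, note that $\E\|w_{k+1}\|_2^2=(1+\sigma^2)\E\|z_k\|_2^2$, and that $\E\|z_k\|_2^2\le C/(\rho N)$ by Lemma \ref{second}(c). The sum telescopes, and the term is at most
\[
\rho\|w_0\|_2^2+\rho\sigma^2\sum_{k<n}\E\|z_k\|_2^2\le C(K^{-1}+\sigma^2).
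\]

For the last term and $k\ge1$, we have $w_k\le Z_{k-1}/(\rho K)$ and $\{k<\tau\}\subset G_{k-1}^Z$. Lemma \ref{rth} bounds the term by $C\omega_NH_BH_ZN^{1-d(r-1)/2}$; the summand $k=0$ obeys the same bound directly. For $d=1$ this tends to $0$ by Assumption B. For $d=2$ it equals $C\omega_N\ell^2N^{-(r-2)/10}$. So the right side of (\ref{errors}) tends to $0$.

Now $\Xi_0=\E e^{-\langle B_n,w_0\rangle}$, and by the Poisson formula
\[
\Xi_n=\E\big[D_n\one_{\{n\le\tau\}}\exp(-\langle\lambda,1-e^{-w_n}\rangle)\big].
\]
We may replace $1-e^{-w_n}$ by $w_n$, since $\E\langle\lambda,w_n^2\rangle\le C/N$. On $\{n\le\tau\}$,
\[
\log D_n=-c(\|w_n\|_1-\|w_0\|_1)-\tfrac12\big(1+O(\sigma^{1/2})\big)c^2\sigma^2\sum_{k<n}\|z_k\|_2^2 .
\]
Thus $D_n\one_{\{n\le\tau\}}-\cE^{(N)}_{n/N}\to0$ in probability, and both terms are bounded.
\end{proof}

\subsection{Identification and uniqueness of the limit}

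We first reduce general initial configurations to regular ones.

\begin{lem}\label{reg}
Suppose Assumption A on the environment. Let $B_0$ be deterministic and $j\le n\le TN$, with $j$ even. Let $\tilde B$ start from independent Poisson variables with means $P^jB_0$. Then, with $C$ independent of $B_0$,
\[
\big|\E e^{-\langle B_n,w_0\rangle}-\E e^{-\langle\tilde B_{n-j},w_0\rangle}\big|\le C\Big(I\big(\tfrac jN,B_0\big)^{1/2}+\frac{j+1}N\frac{\|B_0\|_1}K\Big).
\]
\end{lem}

\begin{proof}
Let $\Gamma_{k,x}(v)=1-\sum_lq_{k,x}(l)(1-v)^l$, and define
\[
v_0=1-e^{-w_0},\qquad v_{k+1}(x)=\sum_{x'}p_1(x-x')\Gamma_{k,x}(v_k(x')).
\]
By the branching property and time reversal of the i.i.d.\ environment, the two expectations in the lemma are
\[
\E\prod_x(1-v_n(x))^{B_0(x)}\qquad\text{and}\qquad\E e^{-\langle P^jB_0,v_{n-j}\rangle}.
\]
For $v\in[0,1]$ we have $\Gamma_{k,x}(v)\le m_{k,x}v$ and $\E\Gamma_{k,x}(v)\ge v-\gamma_Nv^2/2$.

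Let $y_k=v_k$ for $k\le n-j$, and $y_{k+1}(x)=m_{k,x}Py_k(x)$ afterwards. Then $v_k\le y_k\le\bar y_k$, where $\bar y$ solves the same linear recursion from the constant $\|\phi\|_\infty/K$ at time $0$. The process $\rho KP\bar y_k$ satisfies (\ref{dec}) and (\ref{var}) with $\iota=0$. The pointwise bound in Lemma \ref{second}(c), whose proof uses only these two identities, gives $\E\bar y_k(x)^2\le C\ell K^{-2}$. Consequently
\begin{gather*}
\E\Big|\prod_x(1-v_n(x))^{B_0(x)}-e^{-\langle B_0,v_n\rangle}\Big|\le\E\langle B_0,v_n^2\rangle\le C\ell K^{-2}\|B_0\|_1,\\
\E\langle B_0,y_n-v_n\rangle\le Cj\ell K^{-2}\|B_0\|_1 .
\end{gather*}
Finally, $\langle B_0,y_n\rangle-\langle P^jB_0,v_{n-j}\rangle=\sum_{i<j}\langle P^iB_0,\xi_{n-i-1}Py_{n-i-1}\rangle$. These terms are orthogonal, so the second moment of the sum is at most
\[
C\sigma^2\ell K^{-2}\sum_{i<j}\|P^iB_0\|_2^2\le CI(j/N,B_0).
\]
Adding the three errors proves the lemma.
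\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
For the finite dimensional distributions we suppose Assumption B. Let $n/N\to t>\ve>0$ and $j=2\lfloor\ve N/2\rfloor$. Consider any deterministic configurations whose rescaled measures converge to some $\nu$, and let $\lambda$ be their image under $P^j$. By the local limit theorem, $\lambda(x)/(2\rho)-(g_\ve*\nu)(x/\sqrt N)\to0$ uniformly on the parity class of $\lambda$. So the Poisson configuration with means $\lambda$ is regular, and
\[
\langle\lambda,w_{n-j}\rangle=\cZ^{(N)}_{(n-j)/N}(g_\ve*\nu)+o(1)M^{(N)}_{(n-j)/N}.
\]
By Proposition \ref{duality}, Lemma \ref{poly} and the boundedness of $\cE^{(N)}$,
\begin{equation}\label{eps}
\E e^{-\langle\tilde B_{n-j},w_0\rangle}\to L_{t,\ve}(\nu):=\E\big[\cE_{t-\ve}\exp(-\cZ_{t-\ve}(g_\ve*\nu))\big].
\end{equation}
By bounded convergence, $L_{t,\ve}(\nu)\to L_t(\nu,\phi)$ as $\ve\downarrow0$.

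Let $0=t_0<\dots<t_k=s$. Suppose inductively that $(X^{(N)}_{t_i})_{i\le k}$ converges in law to $(X_{t_i})_{i\le k}$, and let $\Phi$ be a bounded continuous function of these variables. Apply the Markov property at time $\lfloor Ns\rfloor$, and then Lemma \ref{reg} to the configuration $B_{\lfloor Ns\rfloor}$. By Lemma \ref{second}(d), the expected error vanishes as $N\to\infty$ and then $\ve\to0$. The main term converges by (\ref{eps}) and Skorokhod's representation theorem. Hence
\[
\E\big[\Phi\,e^{-X^{(N)}_{s+t}(\phi)}\big]\to\E\big[\Phi\,L_t(X_s,\phi)\big].
\]
The laws at fixed times are tight, and Laplace functionals on $C_c^+$ determine them. So the induction proceeds, and the limit is Markov with the stated transitions.

With Lemma \ref{tight} we obtain convergence in $D$, to a law that depends only on $\mu$, $\gamma$, and $\beta$ or $\vartheta$. In particular the reference environment has the same limit. Thus $X$ is continuous by Lemma \ref{tight}, and for $d=1$ it is the process of \cite[Theorem 2.1]{Nak}.
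\end{proof}

\subsection{Necessity of the Lindeberg conditions}

\begin{lem}\label{fourth}
For $d=1$ in the reference environment, $\sup_N\E[X_1^{(N)}(1)^4]<\infty$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
By (\ref{dec}) and (\ref{var}), the second moments of $B_n$ depend only on $B_0$, $\sigma_N$ and $\gamma_N$. Comparing with the reference environment and using Lemma \ref{fourth}, we get $\E X_1^{(N)}(1)^2\to\E X_1(1)^2$. Since $X_1^{(N)}(1)$ converges in law to $X_1(1)$, its square is uniformly integrable.

Put $d_k=(\|B_{k+1}\|_1-\|B_k\|_1)/N$. Then $\sum_{k<N}d_k^2$ is uniformly integrable as well. Indeed, split $X_1^{(N)}(1)$ into a bounded part and a part that is small in $L^2$. The square bracket of the martingale closed by the first part is bounded in $L^2$ by Burkholder's inequality, and that of the second is small in $L^1$. Also $\max_{k<N}|d_k|\to0$ in probability, because $X$ is continuous. Therefore
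\[
\sum_{k<N}\E\Psi(d_k)\to0,\qquad\text{where }\Psi(x)=\frac{x^4}{1+x^2}.
\]

Both $\Psi(x)$ and $\Psi(\sqrt x)$ are convex, and $\Psi(2x)\le16\Psi(x)$. For independent centred $\zeta_i$ and independent fair signs $\epsilon_i$, Jensen's inequality and symmetrization give
\begin{equation}\label{sym}
\sum_i\E\Psi(\zeta_i)\le\E\Psi\Big(\big(\textstyle\sum_i\zeta_i^2\big)^{1/2}\Big)\le\E\Psi\Big(\sum_i\epsilon_i\zeta_i\Big)\le16\,\E\Psi\Big(\sum_i\zeta_i\Big).
\end{equation}
The variable $d_k^e=N^{-1}\sum_x\xi_{k,x}B_k(x)$ is the conditional mean of $d_k$ given $\cF_k$ and the environment. By convexity, $\sum_k\E\Psi(d_k^e)$ and $\sum_k\E\Psi(d_k-d_k^e)$ tend to $0$. We apply (\ref{sym}) conditionally, to the sites in $d_k^e$ and to the particles in $d_k-d_k^e$. This yields
\[
\sum_{k<N}\sum_x\E\Psi\big(\xi_{k,x}B_k(x)/N\big)\to0,\qquad N\|B_0\|_1\,\E\Psi\big((V-m)/N\big)\to0 .
\]
Since $\mu\ne0$, there is $a>0$ such that $\E B_k(x)\ge a\sqrt N$ for at least $aN^{3/2}$ pairs $(k,x)$ with $k<N$. As $B_k(x)$ is independent of $\xi_{k,x}$, Jensen's inequality gives $N^{3/2}\E\Psi(a\xi/\sqrt N)\to0$. This implies the second condition in (L). Moreover $N^2\E\Psi(\xi/N)\le\sigma^2\to0$, so $N^2\E\Psi((V-1)/N)\to0$. This implies the first.
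\end{proof}

\section{Proof of Theorem \ref{sharp}}

For bounded continuous $f$ we always have $\E X_t^{(N)}(f)\to\mu(g_t*f)$. Let $n=\lfloor Nt\rfloor$, and note that $I(t,B_0)$ is bounded by (E).

\begin{proof}[Proof of (i)]
The proof of Lemma \ref{second}(b) uses only $\sigma^2\rho\le C$. With (\ref{var}) it gives $\mathrm{Var}\,X_t^{(N)}(f)\le C\Lambda_n/\ell$. Taking $s=1$ in (\ref{chern}) and (\ref{lap2}) below, we get $\Lambda_n/\ell\le C/(|\vartheta_N|-C)\to0$.
\end{proof}

\begin{proof}[Proof of (ii)]
Fix $\vartheta$. Choose $s_N\in[0,1]$ with $s_N^2\sigma_N^2R_N=1+\vartheta/\log N$, and let $q'=s_Nq+(1-s_N)\E q$. This leaves the law of $V$ unchanged, so Theorem \ref{main} applies to $q'$.

Given the environment, the Laplace functional of $X_t^{(N)}$ is convex in each $q_{k,x}$ separately. Indeed, given $B_k$, it depends on $q_{k,x}$ through the $B_k(x)$-th power of a nonnegative affine function. By Jensen's inequality, replacing $q_{k,x}$ by $q'_{k,x}$ one site at a time can only decrease its expectation. Since $\cE$ is a martingale bounded by $e^{\kappa M_0}$,
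\[
\limsup_N\E\big[1-e^{-X_t^{(N)}(\phi)}\big]\le\E\big[\cE_t(1-e^{-Y_t(\mu)})\big]\le e^{\kappa M_0}\,\E[1\wedge CM_{t/2}].
\]
In the last step we conditioned at time $t/2$ and used Lemma \ref{poly} and the boundedness of $g_{t/2}*\mu$. Here $M_0=\int\phi$ and $C$ do not depend on $\vartheta$. By the local extinction theorem of \cite{BCT}, $\int\phi(x)\mathscr Z^\vartheta_{0,t/2}(dx,\R^2)\to0$ in probability as $\vartheta\to\infty$. So $X_t^{(N)}(\phi)\to0$ for all $\phi\in C_c^+$. The mean measures are tight, and the claim follows.
\end{proof}

\begin{proof}[Proof of (iii)]
Let $\sigma^2R_N=1+\vartheta/\log N$ and $h=\lfloor N^{3/4}\rfloor$, and let $a\sim\sigma^2/h$ solve $a(h-a)=\sigma^2$. Call a time-space site \emph{rich} with probability $a/h$. Every particle has ordinary children according to the law $q^*+a(\delta_0-\delta_1)$, where $q^*$ is built with $\gamma$. At a rich site it also has $h$ \emph{marked} children. Then $\E V=1$, $\E\xi^2=\sigma^2$ and $\gamma_N\to\gamma$.

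Call a particle of generation $n$ \emph{good} if no two marked particles on its ancestral line are within $N^{1/4}$ generations of each other. The mean number of particles that are not good is at most $\|B_0\|_1\,nN^{1/4}a^2=o(K)$. For $0\le f\le1$, let $S$ be the sum of $f(\cdot/\sqrt N)$ over the good particles. It suffices to show that $\E S^2\le(K\,\E X_t^{(N)}(f))^2+o(K^2)$.

We count pairs of separate lines by their paths and marks. In one step a single line has weight $a$ if it is marked and $1-a$ otherwise. A pair has the product of these weights, plus $\sigma^2$ if both lines are at the same site and both are marked. Expand the product over the steps. For good lines, the steps at which $\sigma^2$ is chosen are more than $N^{1/4}$ apart. After the first such step, the remaining ones therefore contribute a factor at most
\[
\sum_{l\ge0}\big(\sigma^2(R_n-R_{\lfloor N^{1/4}\rfloor})\big)^l\to4 .
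\]
Hence pairs with different initial ancestors contribute at most
\[
(K\,\E X_t^{(N)}(f))^2+C\sigma^2\sum_{k<n}\|P^kB_0\|_2^2,
\]
and the last term is $O(\sigma^2K^2)$. In each generation, the mean number of ordered pairs of siblings is $\gamma_N\|B_0\|_1$. The lines issuing from such a pair have total weight at most $1+C\sigma^2(1+R_n)\le C$. So pairs with a common ancestor, including the diagonal, contribute $O(NK)=o(K^2)$.
\end{proof}

\section{Proof of some facts}\label{facts}

\begin{proof}[Proof of Lemma \ref{second}]
(a) We use the usual Laplace transform bound for renewal sequences: if the bracket is positive, then
\begin{equation}\label{chern}
\Lambda_n\le e^{sn/N}\Big[1-\sigma^2\sum_{j\ge1}u_je^{-sj/N}\Big]^{-1}.
\end{equation}
For $d=1$ the bracket is at least $1-Cs^{-1/2}$. For $d=2$ and $1\le s\le N$ it equals
\begin{equation}\label{lap2}
-\frac{\vartheta_N}{\log N}+\sigma^2\Big(\frac{\log s}\pi+O(1)\Big).
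\end{equation}
Take $s$ to be a large constant for the first claim, and $s=1/\delta$ for the second.

(b) Iterating (\ref{dec}) gives
\begin{equation}\label{mild}
P^iA_n(x)=P^{n+i}A_0(x)+\sum_{j=1}^n\sum_y\Delta_{n-j,y}\big(p_{i+j-1}(x-\cdot)\big).
\end{equation}
We square, use (\ref{var}), and sum over $x$:
\begin{equation}\label{l2}
\E\|P^iA_n\|_2^2\le\|P^{n+i}A_0\|_2^2+\sum_{j=1}^n\big(\sigma^2u_{i+j}\E\|A_{n-j}\|_2^2+C\iota u_{i+j-1}\|A_0\|_1\big).
\end{equation}
For $i=0$ this is a renewal inequality, so
\begin{equation}\label{ren}
\E\|A_n\|_2^2\le\sum_{k\le n}U_{n-k}\big(\|P^kA_0\|_2^2+C\iota\rho\|A_0\|_1\big).
\end{equation}
Now sum over $n$, and use $\sigma^2\rho\le C$ and $N^{d/2-1}=\ell/\rho$.

(c) The first bound follows from (\ref{ren}). For the second, (\ref{mild}) and (\ref{var}) show that $a_n=\sup_x\E A_n(x)^2$ satisfies $a_n\le C\rho^2+\sigma^2\sum_{j=1}^nu_ja_{n-j}$. Hence $a_n\le C\rho^2\Lambda_n$.

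(d) Since $\|P^jA_0\|_2^2\le u_j\|A_0\|_1^2$, condition (E) implies that $I(T,A_0)$ is bounded. Then (b) and (\ref{var}) give $\E\|A_n\|_1^2\le CK^2$. For $d=1$ the rest follows from (\ref{Ione}), so let $d=2$.

From $U=\sum_l\sigma^{2l}u^{*l}$ we get $nU_n=\sigma^2((ju_j)_{j\ge1}*U*U)(n)\le C\sigma^2\Lambda_n^2$. Thus $U_n\le C\ell/n$. Let $n=\lfloor Nt\rfloor$ with $t>0$. Splitting the sum in (\ref{ren}) into two halves gives
\[
\E\|A_k\|_2^2\le C_t\,\ell K^2/N\qquad\text{for }n/2\le k\le n.
\]
Now sum (\ref{l2}) over $i\le\ve N$ and divide by $K^2$. The first term contributes at most $C_t\ve$. By (b), so do the terms with $\sigma^2$ and $j>n/2$. The remaining terms contribute at most
\[
\frac{C_t}N\sum_{i\le\ve N}\sum_{j=1}^n\frac1{i+j}\le C_t\,\ve\log(1/\ve)+o(1)\qquad(\ve\le1/2).
\]
This proves the second claim; for $t=0$ it is (E).

For the last claim let $Q_k=K^2I(1,A_k)$. Applying (\ref{l2}) to a single step and summing over $i\le N$,
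\[
\E[Q_{k+1}|\cF_k]-Q_k\le(\sigma^2R_{N+1}-1)\|A_k\|_2^2+\|P^{N+1}A_k\|_2^2+C\rho\|A_k\|_1 .
\]
In the window, $\sigma^2R_{N+1}-1\le C\sigma^2$. So the right side is at most
\[
C\big(\sigma^2\|A_k\|_2^2+\|A_k\|_1^2/N+\rho\|A_k\|_1\big),
\]
whose expectations add up to $O(K^2)$ over $k<TN$. Optional stopping gives $\E Q_\tau\le CK^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{step}]
Let $\zeta=Vw(x+e)$ and $\nu_s=\E[\zeta^s|q]$, so that $\nu_1=mz$. Put $h=\nu_1+\log\E[e^{-\zeta}|q]$. Then $0\le h\le\min\{\nu_1,\nu_2/2\}$. We claim that
\[
|h-\tfrac12(\nu_2-\nu_1^2)|\le C\nu_r .
\]
If $\nu_r\ge2^{-r}$, this holds because $\nu_2\le\nu_r^{2/r}\le C\nu_r$. Otherwise $s=1-\E[e^{-\zeta}|q]$ lies in $[0,\nu_1]\subset[0,\frac12]$. We have $s=\nu_1-\nu_2/2+O(\nu_r)$ and $\nu_1^3\le\nu_1\nu_2\le\nu_r$, and the claim follows from $\log(1-s)=-s-s^2/2+O(s^3)$. Taking expectations and using the definition of $c$,
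\begin{equation}\label{Eh}
\E h=c\sigma^2z^2+\tfrac12(1+\gamma_N)\big(P(w^2)(x)-z^2\big)+O\big(\E V^r\,P(w^r)(x)\big).
\end{equation}

Let $F(s)=e^{-bs}$ for $s\ge0$, so that $\alpha=\E F(mz-h)$. For $0\le s\le h$,
\[
|F(mz-s)-F(z)|\le\min\{1,b|\xi|z+bh\}\le(b|\xi|z)^{r-2}+(bh)^{r/2-1}.
\]
Integrating in $s$ and using Young's inequality, we get
\begin{equation}\label{s1}
|F(mz-h)-F(mz)-bhF(z)|\le2(bh)^{r/2}+(b|\xi|z)^r .
\end{equation}
In the same way,
\begin{equation}\label{s2}
\big|\E[-c\eta zF(z+\eta z)]-c\sigma^2bz^2F(z)\big|\le Cbz^2(b\sigma z)^{r-2}\le C(bz^2)^{r/2}+C(b\sigma z)^r .
\end{equation}
The second order Taylor remainder of $F(z+\xi z)$ is at most $\min\{|b\xi z|^2,|b\xi z|^3\}\le|b\xi z|^r$, and likewise for $\eta$. Since $\xi$ and $\eta$ have the same first two moments and $\sigma^r\le\E|\xi|^r$,
\begin{equation}\label{s3}
|\E F(mz)-\E F(z+\eta z)|\le2(bz)^r\,\E|\xi|^r .
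\end{equation}
When we combine (\ref{Eh})--(\ref{s3}), the terms $c\sigma^2bz^2F(z)$ cancel. To bound the errors, use $h\le m_2P(w^2)(x)$, $\E m_2^{r/2}\ge1$, $z^r\le P(w^2)(x)^{r/2}\le P(w^r)(x)$, and $(b\rho)^{r/2}\le b^r+\rho^{r-1}b$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{rth}]
For $d=2$ let $n_0=\lfloor N^{9/10}\rfloor$, so that $\sigma^2R_{n_0}\to9/10$. For $d=1$ let $n_0=\lfloor\delta N\rfloor$ with $\delta$ small. Since $r<2.05$, in both cases
\begin{equation}\label{small}
\binom r2\sigma^2R_{n_0}\le0.98,\qquad\omega_N\sum_{i<n_0}\sum_yp_i(y)^r\to0 .
\end{equation}
The second statement is Assumption B together with $\sum_yp_i(y)^r\le C(i+1)^{-d(r-1)/2}$. Rosenthal's inequality, conditionally on the environment, gives
\begin{equation}\label{ros}
\E\big[|\Delta_{k,y}(f)|^r\,\big|\,\cF_k\big]\le C\omega_N\big(A_k(y)^r+\iota\rho^{r-1}A_k(y)\big)P(|f|^r)(y).
\end{equation}

Write $G_k=G_k^A$. Fix $n$ and $x$, let $j=n\wedge n_0$, and set
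\[
\Sigma=\one_{G_{n-j}}P^jA_{n-j}(x)+\sum_{i=1}^j\one_{G_{n-i}}\sum_y\Delta_{n-i,y}\big(p_{i-1}(x-\cdot)\big).
\]
On $G_n$ we have $\Sigma=A_n(x)$. So $F_n(x):=\E|\Sigma|^r$, which is finite, dominates $\E[A_n(x)^r;G_n]$. Ordered by time and then by site, the partial sums $\Sigma'$ form a martingale, and hence $\E|\Sigma'|^r\le F_n(x)$. To each increment we apply Taylor's inequality
\[
|a+s|^r\le|a|^r+r|a|^{r-2}as+\binom r2|a|^{r-2}s^2+|s|^r\qquad(2\le r\le3).
\]
The linear terms have mean zero, the quadratic terms are given by (\ref{var}), and the last terms are bounded by (\ref{ros}). For $k=n-i$, the inequalities of Young and H\"older give
\[
\E[|\Sigma'|^{r-2}A_k(y)^2;G_k]\le\tfrac{r-2}rF_n(x)+\tfrac2rF_k(y),\qquad
\E[|\Sigma'|^{r-2}A_k(y);G_k]\le F_n(x)^{1-2/r}F_k(y)^{1/r}.
\]

Let $\|\cdot\|_*$ be the supremum norm if $A=B$ and the $\ell^1$ norm if $A=Z$. Put
\[
\bar F_n=\max_{k\le n}\|F_k\|_*,\qquad J_n(x)=\E[(P^jA_{n-j}(x))^r;G_{n-j}].
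\]
Summing over $i$ and $y$ and using (\ref{small}), we obtain
\[
\bar F_n\le\max_{k\le n}\|J_k\|_*+(0.98+o(1))\bar F_n+C\iota\big(\rho\bar F_n^{1-1/r}+\rho^r\big).
\]
Therefore $\bar F_n\le C\max_{k\le n}\|J_k\|_*+C\iota\rho^r$.

For $k\le n_0$, Jensen's inequality gives $\|J_k\|_*\le\|\E A_0^r\|_*$. This is $O(\rho^r)$ for $B$ and $O(\rho^{r-1}K)$ for $Z$. Let $k>n_0$. If $d=1$, then $\|J_k\|_*\le\bar F_{k-n_0}$, and a bounded number of iterations completes the proof. If $d=2$, then on $G_{k-n_0}$
\[
P^{n_0}A_{k-n_0}\le C\Theta_AK/n_0\le C\rho N^{1/10}\Theta_A .
\]
Hence $\|J_k\|_*\le C(\rho N^{1/10}\Theta_A)^{r-2}\|\E A_{k-n_0}^2\|_*$, and Lemma \ref{second}(c) completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{fourth}]
For martingale differences $\zeta_i$ in a Hilbert space, the inequalities of Burkholder and Minkowski give $\|\sum\zeta_i\|_{L^4}^2\le C\sum\|\zeta_i\|_{L^4}^2$. Apply this in $\ell^2(\Z)$ to the time steps in (\ref{mild}) with $i=0$. Then apply it again, conditionally, within the step at time $n-j$. That step consists of one term of norm $\sigma B_{n-j}(y)u_j^{1/2}$ for each site $y$, followed by one term of norm at most $Cu_{j-1}^{1/2}$ for each particle. Since $\E\|B_k\|_1^2\le CN^2$, the numbers $Q_n=(\E\|B_n\|_2^4)^{1/2}$ satisfy
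\[
Q_n\le C\|P^nB_0\|_2^2+C\sum_{j=1}^n\big(\sigma^2u_jQ_{n-j}+Nu_{j-1}\big).
\]
This is the renewal inequality used for (\ref{ren}), with $C\beta^2$ in place of $\beta^2$. By Lemma \ref{second}(a), $\sum_{k\le N}Q_k\le CN^{5/2}$. The same argument for the total mass gives
\[
(\E\|B_N\|_1^4)^{1/2}\le CN^2+C\sum_{k<N}(\sigma^2Q_k+N)\le CN^2 .\qedhere
\]
\end{proof}

\end{document}
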